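\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\SHS}{\mathcal{SH}^{S^1}\!}
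\newcommand{\Lmot}{L_{\mathrm{mot}}}
\newcommand{\LNis}{L_{\mathrm{Nis}}}
\newcommand{\upi}{\underline{\pi}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cod}{cod}

\title{Morel's theorems via the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a fiber sequence of connected Nisnevich sheaves over an arbitrary field, the base is $\A^1$-invariant whenever the fiber and the total space are. This contains Morel's structure theorems for unstable motivic homotopy theory, and frees them from the assumption that the field is perfect. In particular, over every field, strongly $\A^1$-invariant abelian sheaves are strictly $\A^1$-invariant. We then extend the result, with a shift in connectivity, to all noetherian base schemes of finite dimension. The proof rests on the birational geometry of the projective line over a henselian base.
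\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Most arguments in unstable motivic homotopy theory at some point deloop a motivic space, or take its Postnikov tower. These operations are performed on Nisnevich sheaves, and there is no formal reason for the result to be $\A^1$-invariant again. The proof of Voevodsky's slice conjectures by Bachmann and Elmanto is a typical instance. Its passage from spaces to $S^1$-spectra \cite[Lemma 5.2]{BE} goes through the recognition principle of \cite{EHKSY}, whose first step is the $\A^1$-invariance of iterated bar constructions.

Recall that a Nisnevich sheaf of groups $G$ is \emph{strongly $\A^1$-invariant} if $H^0(-,G)$ and $H^1(-,G)$ are $\A^1$-invariant. An abelian sheaf is \emph{strictly $\A^1$-invariant} if all of its cohomology is. The arguments just mentioned depend on the following results of Morel.

\begin{theorem}[{\cite[Theorems 5.46, 6.1 and 6.46]{Mor}}] \label{thm:morel}
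Let $k$ be a perfect field.
\begin{enumerate}
\item Every strongly $\A^1$-invariant sheaf of abelian groups on $\Sm_k$ is strictly $\A^1$-invariant.
\item The homotopy sheaves $\upi_n$, $n \ge 1$, of a pointed motivic space are strongly $\A^1$-invariant.
\item If $G$ is a group in motivic spaces, then $\B G$ is $\A^1$-invariant if and only if $\upi_0 G$ is strongly $\A^1$-invariant.
\end{enumerate}
\end{theorem}

The heart of the matter is (1). Morel proves it by constructing transfers on contractions of the sheaf and an explicit Rost--Schmid complex; see \cite{Bac} for a complete account. Perfectness is needed there in order to apply purity at every point of a smooth variety. The hypothesis has propagated through the subject, and is still present in recent work such as \cite[\S2.1]{ABH} and \cite[\S2]{BH}. For sheaves \emph{with transfers}, the analogous theorem of Voevodsky \cite{Voe} was extended to imperfect fields by Suslin \cite{Sus}, after inverting the characteristic, and integrally by Druzhinin \cite{Dru1}. To our knowledge, (1) has not been proved over any imperfect field, and no version of it is available over a base of positive dimension.

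This paper settles both cases. Over a field, everything follows from a single statement.

\begin{theorem} \label{thm:field}
Let $k$ be any field, and let $\cF \to \cX \to \cY$ be a fiber sequence of pointed connected Nisnevich sheaves of spaces on $\Sm_k$. If $\cF$ and $\cX$ are $\A^1$-invariant, then so is $\cY$.
\end{theorem}

Applied to $K(M,n) \to * \to K(M,n+1)$, this gives part (1) of Theorem \ref{thm:morel} over every field. Parts (2) and (3) follow just as quickly. So does the fact that $\A^1$-invariant quotients of strongly $\A^1$-invariant sheaves of groups are strongly $\A^1$-invariant; see Corollary \ref{cor:morel}. We use none of Morel's theorems, so the proof is new for perfect fields as well.

Since imperfect residue fields are now allowed, we can argue by induction over the points of a base scheme.

\begin{theorem} \label{thm:base}
Let $S$ be a noetherian scheme of dimension $\le e$, and let $\cF \to \cX \to \cY$ be a fiber sequence of pointed Nisnevich sheaves of spaces on $\Sm_S$.
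\begin{enumerate}
\item If all three terms are $e$-connected, and $\cF$ and $\cX$ are $\A^1$-invariant, then $\cY$ is $\A^1$-invariant.
\item If $\cY$ is $(e+1)$-connected, then $\Lmot \cF \to \Lmot \cX \to \Lmot \cY$ is a fiber sequence.
\end{enumerate}
\end{theorem}

For example, an abelian sheaf on $\Sm_S$ is strictly $\A^1$-invariant as soon as its cohomology in degrees $\le e+1$ is $\A^1$-invariant. We also obtain a recognition principle for $S^1$-spectra and a simplicial suspension theorem over $S$, in particular over $\Z$. Some shift is necessary. Over a discrete valuation ring there are sheaves which are strongly but not strictly $\A^1$-invariant (Example \ref{ex:dvr}), so our bound is sharp for $e=1$.

The idea is already visible in the following special case. Let $M$ be strongly $\A^1$-invariant, and suppose we want to understand $H^2(-,M)$. If $T$ is henselian local of dimension $d$, then the general bound on the cohomological dimension of $\PP^1_T$ is $d+1$. However, $\PP^1_T$ is glued from henselian local schemes and from its local ring at the generic point of the closed fiber. The overlaps are again \emph{local}, and have dimension only $d$. Hence if $H^1$ and $H^2$ vanish on local rings of dimension $\le d$, then $H^2(\PP^1_T,M)=0$. Gabber's presentation lemma turns this into the vanishing of $H^2$ on local rings of dimension $d+1$, so there is an induction. A final application of Gabber's lemma yields $\A^1$-invariance.

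Several ingredients are standard. The gluing is the one familiar from the theory of Beilinson--Drinfeld Grassmannians. The use of Gabber's lemma under a hypothesis on $\PP^1$, rather than $\A^1$, is due to Colliot-Th\'el\`ene, Hoobler and Kahn \cite{CTHK}. Lemmas \ref{lemm:preconn} and \ref{lemm:generic-conn} are unstable forms of arguments of Ayoub \cite{Ayo}, Schmidt--Strunk \cite{SS}, Deshmukh--Hogadi--Kulkarni--Yadav \cite{DHKY} and Druzhinin \cite{Dru2}. What is new is the induction in \S\ref{sec:field} and its extension in \S\ref{sec:base}.

\subsection*{Notation and conventions}
Throughout, $S$ is a noetherian scheme of finite dimension, $k$ is a field, and $\Sm_S$ is the category of smooth $S$-schemes of finite type. A \emph{sheaf} is a Nisnevich sheaf of spaces on $\Sm_S$. Connectivity, homotopy sheaves, classifying spaces $\B G$ and homotopy orbits are all taken in the $\infty$-topos of sheaves. We write $\cY^\circ \subset \cY$ for the base point component of a pointed sheaf, and $\cY^{\A^1}$ for the sheaf $\cY(\A^1 \times -)$.

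We call $\cY$ \emph{motivic} if $\cY \to \cY^{\A^1}$ is an equivalence, and denote the category of such sheaves by $\Spc(S)$. The localization $\Lmot$ onto $\Spc(S)$ is the colimit of the iterates of $\LNis \circ \Sing$, and it preserves finite products \cite{MV}. A sheaf of groups $G$ is strongly $\A^1$-invariant precisely when $\B G$ is motivic.

A noetherian $S$-scheme is \emph{essentially smooth} if it is a cofiltered limit of smooth $S$-schemes along affine \'etale maps. We evaluate presheaves on such a scheme by passing to the colimit. This preserves Nisnevich excision and $\A^1$-invariance. An essentially smooth local scheme is a limit of local schemes $\Spec \cO_{X,x}$ of the same dimension, with $X \in \Sm_S$. We put $\cod_X(x) = \dim \cO_{X,x}$.

The small Nisnevich topos of a noetherian scheme of dimension $\le d$ has homotopy dimension $\le d$ \cite[\S3]{CM}. Thus Postnikov towers converge, and equivalences and connectivity can be tested on essentially smooth henselian local schemes.

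A section of a pointed sheaf $\cY$ over $X$ is \emph{trivial} if it lies in the base point component of the space $\cY(X)$. A section over $\A^1_V$ is \emph{constant} if it is homotopic to one pulled back from $V$.

\section{Some birational geometry of the relative projective line} \label{sec:line}

Let $T$ be an essentially smooth henselian local scheme. Denote by $\eta$ the generic point of the closed fiber of $\PP^1_T \to T$, and put
\[ O = \Spec \cO_{\PP^1_T,\eta}. \]
For a closed point $w$ of the closed fiber, let $H_w$ be the henselization of $\PP^1_T$ at $w$, and put
\[ O_w = H_w \times_{\PP^1_T} O. \]
All of these schemes are essentially smooth, and $\dim O = \dim T$. The closed fiber of $H_w \to T$ is the spectrum of a discrete valuation ring. We denote its generic point by $\eta_w$.

\begin{lemma} \label{lemm:local}
\begin{enumerate}
\item Every closed subscheme $W \subset \PP^1_T$ with $\eta \notin W$ is finite over $T$.
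\item The scheme $O_w$ is the localization of $H_w$ at $\eta_w$. In particular it is local.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The scheme $W$ is proper over the local scheme $T$, and has finite closed fiber.

(2) The scheme $O_w$ consists of those points of $H_w$ whose image in $\PP^1_T$ specializes to $\eta$. These include all generizations of $\eta_w$. Suppose conversely that $y \in H_w$ does not specialize to $\eta_w$. Then its closure $Z$ meets the closed fiber only in the closed point. Thus $Z$ is the henselization of a $T$-scheme of finite type at an isolated point of the closed fiber. Since $T$ is henselian, $Z$ is finite over $T$ \cite[Tag 04GG]{Stacks}. The image of $Z$ in $\PP^1_T$ is therefore closed. It contains the image of $y$ and does not contain $\eta$, so $y \notin O_w$.
\end{proof}

We write $\prod'$ for the weak product of pointed spaces, that is, the filtered colimit of the finite subproducts.

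\begin{proposition} \label{prop:adelic}
For every pointed sheaf $\cY$, restriction induces a natural equivalence
\[ \fib\big(\cY(\PP^1_T) \to \cY(O)\big) \simeq {\prod_w}' \fib\big(\cY(H_w) \to \cY(O_w)\big). \]
\end{proposition}
\begin{proof}
Let $W \subset \PP^1_T$ be closed, with $\eta \notin W$. By Lemma \ref{lemm:local}(1), $W$ is the disjoint union of its henselizations at its finitely many closed points. Consequently $\coprod_{w \in W} H_w \to \PP^1_T$ is a limit of \'etale neighborhoods of $W$. Nisnevich excision gives
\[ \fib\big(\cY(\PP^1_T) \to \cY(\PP^1_T \setminus W)\big) \simeq \prod_{w \in W} \fib\big(\cY(H_w) \to \cY(H_w \setminus W)\big). \]
Now pass to the colimit over $W$. The limit of the schemes $\PP^1_T \setminus W$ is $O$, and hence the limit of the schemes $H_w \setminus W$ is $O_w$.
\end{proof}

\begin{corollary} \label{cor:lift}
Let $\cF \to \cX \to \cY$ be a fiber sequence of pointed connected sheaves. Assume that $\cF(V)$ is connected for every essentially smooth local scheme $V$. Then every section of $\cY$ over $\PP^1_T$ which is trivial on $O$ lifts to a section of $\cX$ over $\PP^1_T$.
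\end{corollary}
\begin{proof}
By Proposition \ref{prop:adelic}, it suffices to show that
\[ \pi_0 \fib\big(\cX(H_w) \to \cX(O_w)\big) \to \pi_0 \fib\big(\cY(H_w) \to \cY(O_w)\big) \]
is surjective for every $w$. Since $\cX(H_w)$ and $\cY(H_w)$ are connected, these two sets are quotients of $\pi_1 \cX(O_w)$ and $\pi_1 \cY(O_w)$, respectively. By Lemma \ref{lemm:local}(2), the space $\cF(O_w)$ is connected. Hence $\pi_1 \cX(O_w) \to \pi_1 \cY(O_w)$ is surjective.
\end{proof}

\section{Constant and generically trivial sections} \label{sec:sections}

We begin with some formal observations, which hold over any base.

\begin{lemma} \label{lemm:formal}
\begin{enumerate}
\item Let $\cF \to \cX \to \cY$ be a fiber sequence of pointed sheaves, with $\cY$ connected. If $\cF$ and $\cY$ are motivic, then so is $\cX$.
\item If $\cX$ is a pointed motivic space, then $\cX^\circ$ is motivic.
\item Let $\cY$ be a pointed connected sheaf such that $\Omega \cY$ is motivic. Then $\cY \simeq (\cY^{\A^1})^\circ$. In particular, for $V$ essentially smooth, a section of $\cY$ over $\A^1_V$ is constant provided that it is trivial on $\A^1_T$ for every henselization $T$ of $V$.
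\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $\cX \to \cX^{\A^1}$ lies over the connected sheaf $\cY \simeq \cY^{\A^1}$, and is an equivalence on the fibers over the base point.

(2) We have inclusions of subsheaves $\cX^\circ \subset (\cX^\circ)^{\A^1} \subset \cX^{\A^1} \simeq \cX$. Restriction to the zero section shows that the first one is an equality.

(3) The map $\cY \to (\cY^{\A^1})^\circ$ is a map of pointed connected sheaves which induces an equivalence on loops.
\end{proof}

For the rest of this section we work over a field $k$. The only deep geometric input of the paper is Gabber's presentation lemma.

\begin{theorem}[{\cite[Theorem 3.1.1]{CTHK}, \cite[Theorem 1.1]{HK}}] \label{thm:gabber}
Let $X \in \Sm_k$ be irreducible of dimension $n$, let $Z \subsetneq X$ be closed, and let $x \in Z$. After replacing $X$ by an open neighborhood of $x$, there are an open subscheme $V \subset \A^{n-1}_k$ and an \'etale map $\varphi\colon X \to \A^1_V$ with the following properties: $Z$ is finite over $V$, the map $\varphi|_Z$ is a closed immersion, and $\varphi^{-1}(\varphi(Z)) = Z$.
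\end{theorem}

The first reference covers all infinite fields, perfect or not, and the second covers finite fields. If $x$ is not closed, one applies them at a closed specialization of $x$.

\begin{lemma} \label{lemm:patch}
Let $\cY$ be a pointed sheaf on $\Sm_k$, let $x \in X \in \Sm_k$, and let $\sigma \in \cY(X)$ be trivial on a dense open subscheme. Suppose that $\sigma$ is not trivial on any neighborhood of $x$. Then, after shrinking $X$ around $x$, there are $V \in \Sm_k$, a map $\varphi\colon X \to \A^1_V$ and a section $\tilde\sigma \in \cY(\PP^1_V)$ such that:
\begin{enumerate}
\item $\varphi^* \tilde\sigma \simeq \sigma$;
\item $\tilde\sigma$ is trivial on the section at infinity;
\item the image $v \in V$ of $x$ satisfies $\cod_V(v) = \cod_X(x) - 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $X$ is irreducible. Let $Z \subsetneq X$ be a closed subset outside of which $\sigma$ is trivial. Then $x \in Z$, and we choose $\varphi$ as in Theorem \ref{thm:gabber}. Being finite over $V$, the scheme $\varphi(Z)$ is closed in $\PP^1_V$ and misses the section at infinity. The maps $X \to \PP^1_V$ and $\PP^1_V \setminus \varphi(Z) \to \PP^1_V$ form a Nisnevich square. Gluing $\sigma$ to the trivial section gives $\tilde\sigma$. Finally, $x$ is a closed point of its fiber over $V$, which is a smooth curve. So (3) follows from the codimension formula for flat maps \cite[Theorem 2.1]{BE}.
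\end{proof}

\begin{lemma} \label{lemm:efface}
Let $\cY$ be a pointed sheaf on $\Sm_k$ with the following property.
\begin{equation} \tag{P} \label{eq:P}
\text{For all $V \in \Sm_k$, every section of $\cY$ over $\PP^1_V$ is constant on $\A^1_V$.}
\end{equation}
Assume that $\cY(K)$ is connected for every function field $K$ of a connected smooth $k$-scheme. Then $\cY(V)$ is connected for every essentially smooth local scheme $V$.
\end{lemma}
\begin{proof}
It is enough to show that any $\sigma \in \cY(X)$, with $X \in \Sm_k$, is trivial near any $x \in X$. By assumption $\sigma$ is generically trivial. If it is not trivial near $x$, we obtain $\tilde\sigma$ as in Lemma \ref{lemm:patch}. By \eqref{eq:P} and symmetry, $\tilde\sigma$ is constant on both standard affine charts. Thus its restrictions to the sections $1$ and $\infty$ are homotopic, and $\tilde\sigma$ is trivial on $\A^1_V$. Then $\sigma$ is trivial near $x$ after all.
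\end{proof}

Every motivic space satisfies \eqref{eq:P}. So we recover the familiar fact that a connected motivic space has connected sections over essentially smooth local schemes.

\section{Proof of Theorem \ref{thm:field}} \label{sec:field}

\begin{proof}[Proof of Theorem \ref{thm:field}]
The sheaf $\Omega \cY \simeq \fib(\cF \to \cX)$ is motivic, so Lemma \ref{lemm:formal}(3) applies to $\cY$. For $d \ge 0$, consider the following assertions.
\begin{enumerate}
\item[$(C_d)$] $\cY(V)$ is connected for every essentially smooth local scheme $V$ of dimension $\le d$.
\item[$(P_d)$] For every essentially smooth scheme $V$ of dimension $\le d$, every section of $\cY$ over $\PP^1_V$ is constant on $\A^1_V$.
\end{enumerate}
Since $\cY$ is connected and fields are henselian, $(C_0)$ holds.

\emph{Step 1: $(C_d)$ implies $(P_d)$.}
By Lemma \ref{lemm:formal}(3), it suffices to show that a section $\sigma \in \cY(\PP^1_T)$ is trivial on $\A^1_T$, where $T$ is essentially smooth, henselian local and of dimension $\le d$. We use the notation of \S\ref{sec:line}. The scheme $O$ is local of dimension $\le d$, so $\sigma$ is trivial on $O$ by $(C_d)$. Since $\cF$ is motivic and connected, Lemma \ref{lemm:efface} shows that the hypothesis of Corollary \ref{cor:lift} holds. Hence $\sigma$ lifts to $\cX(\PP^1_T)$. This lift is trivial on $\A^1_T$, because $\cX(\A^1_T) \simeq \cX(T)$ is connected. So is $\sigma$.

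\emph{Step 2: $(C_d)$ implies $(C_{d+1})$.}
Let $x \in X \in \Sm_k$ with $\cod_X(x) \le d+1$, and let $\sigma \in \cY(X)$. We must show that $\sigma$ is trivial near $x$. It is generically trivial by $(C_0)$, so we may assume that we are in the situation of Lemma \ref{lemm:patch}. The local scheme $V' = \Spec \cO_{V,v}$ has dimension $\le d$. By $(P_d)$, the section $\tilde\sigma$ is constant on $\A^1_{V'}$. By $(C_d)$, it is then trivial there. Since $\Spec \cO_{X,x} \to \A^1_V$ factors through $\A^1_{V'}$, the section $\sigma$ is trivial on $\Spec \cO_{X,x}$.

\emph{Step 3: $\cY$ is motivic.}
By the first two steps, $(P_d)$ holds for all $d$, and so $\cY$ satisfies \eqref{eq:P}. Replacing $V$ by $\A^1 \times V$, we see that $\cY^{\A^1}$ satisfies \eqref{eq:P} too.

Let $K$ be the function field of a connected smooth $k$-scheme. The map $\cX \to \cY$ has connected fibers, and $\A^1_K$ has homotopy dimension $\le 1$. Hence every section of $\cY$ over $\A^1_K$ lifts to $\cX$. Since $\cX(\A^1_K) \simeq \cX(K)$ is connected, so is $\cY^{\A^1}(K)$.

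Lemma \ref{lemm:efface} now shows that the sheaf $\cY^{\A^1}$ is connected. Therefore $\cY \simeq \cY^{\A^1}$, by Lemma \ref{lemm:formal}(3).
\end{proof}

We now derive Morel's theorems.

\begin{corollary} \label{cor:morel}
Let $k$ be any field.
\begin{enumerate}
\item Every strongly $\A^1$-invariant sheaf of abelian groups on $\Sm_k$ is strictly $\A^1$-invariant.
\item If $\cX$ is a pointed motivic space, then $\upi_1 \cX$ is strongly $\A^1$-invariant, and $\upi_n \cX$ is strictly $\A^1$-invariant for $n \ge 2$.
\item If $G$ is a group in $\Spc(k)$, then $\B G$ is motivic if and only if $\upi_0 G$ is strongly $\A^1$-invariant.
\item A pointed connected sheaf is motivic if and only if all of its homotopy sheaves are strongly $\A^1$-invariant. In this case its Postnikov truncations are motivic as well.
\item If $G \to Q$ is an epimorphism of sheaves of groups, $G$ is strongly $\A^1$-invariant and $Q$ is $\A^1$-invariant, then $Q$ is strongly $\A^1$-invariant.
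\end{enumerate}
\end{corollary}
\begin{proof}
(1) Apply Theorem \ref{thm:field} to $K(M,n) \to * \to K(M,n+1)$, by induction on $n \ge 1$.

(3) The group $G^\circ$ is motivic by Lemma \ref{lemm:formal}(2). So $\B G^\circ$ is motivic, by Theorem \ref{thm:field} applied to $G^\circ \to * \to \B G^\circ$. Now consider the fiber sequence
\[ \B G^\circ \to \B G \to \B \upi_0 G. \]
Theorem \ref{thm:field} gives one implication, and Lemma \ref{lemm:formal}(1) gives the other.

(2) For $n \ge 1$, the sheaf $\B \Omega^n \cX \simeq (\Omega^{n-1} \cX)^\circ$ is motivic. Apply (3) and then (1).

(4) Necessity is (2). If the homotopy sheaves are strongly $\A^1$-invariant, then every $K(\upi_n, n)$ is motivic by (1). Hence all truncations are motivic by Lemma \ref{lemm:formal}(1), and so is their limit.

(5) Let $N$ be the kernel. Lemma \ref{lemm:formal}(1), applied to $Q \to \B N \to \B G$, shows that $\B N$ is motivic. Apply Theorem \ref{thm:field} to $\B N \to \B G \to \B Q$.
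\end{proof}

\begin{remark}
In the terminology of \cite[\S2.1]{ABH}, part (5) says that every strongly $\A^1$-invariant sheaf of groups is \emph{very} strongly $\A^1$-invariant. This is recorded there for abelian sheaves over perfect fields. Quotients of strongly $\A^1$-invariant sheaves over perfect fields were also studied by Choudhury and Hogadi \cite{CH}.
\end{remark}

\begin{example} \label{ex:ZGm}
In Theorem \ref{thm:field} one cannot drop the assumption that $\cF$ is connected. The following example is taken from \cite{Cho}. Let $M = \Z[\Gm]$ be the free abelian sheaf on the sheaf of sets $\Gm$. For $X$ smooth and connected we have $M(X) = \Z[\cO(X)^\times]$, so $M$ is $\A^1$-invariant. On the other hand, $H^1(\A^1_k, M)$ is the cokernel of
\[ \Z[k(t)^\times] \to \bigoplus_w \Z[K_w^\times]/\Z[\cO_w^\times]. \]
Here $w$ runs through the closed points of $\A^1_k$, the ring $\cO_w$ is the henselization at $w$, and $K_w$ is its fraction field. The cokernel is non-zero, because $K_w$ contains elements of non-zero valuation which do not lie in $k(t)$. So the base of the fiber sequence $M \to * \to \B M$ is not motivic.
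\end{example}

\section{Proof of Theorem \ref{thm:base}} \label{sec:base}

In this section $S$ is noetherian of dimension $\le e$. Motivic localization over $S$ need not preserve connectivity, so we work with a weaker condition which it does preserve. By convention, a pointed space is $m$-connected for every $m<0$.

\begin{definition}
A pointed presheaf $\cY$ is \emph{$n$-preconnected} if $\cY(X)$ is $(n - \dim X)$-connected for every non-empty essentially smooth scheme $X$.
\end{definition}

\begin{lemma} \label{lemm:preconn}
Let $\cY$ be a pointed sheaf.
\begin{enumerate}
\item Suppose that $\cY(T)$ is $(n - \dim T)$-connected for every essentially smooth henselian local scheme $T$. Then $\cY$ is $n$-preconnected. In particular, $n$-connected sheaves are $n$-preconnected.
\item If $\cY$ is $n$-preconnected, then so is $\Lmot \cY$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We prove that $\cY(X)$ is $(n - \dim X)$-connected by induction on $\dim X$, for all $\cY$ and $n$ at once. Passing to iterated loop sheaves, it suffices to show that $\cY(X)$ is connected when $\dim X \le n$.

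Let $\sigma \in \cY(X)$, and let $U \subset X$ be maximal among the open subschemes on which $\sigma$ is trivial. Suppose that $U \ne X$. Let $x$ be a generic point of $X \setminus U$, and let $T$ be the henselization of $X$ at $x$. The space $\cY(T)$ is connected by assumption, and $\cY(T \setminus x)$ is simply connected by induction. Hence $\fib(\cY(T) \to \cY(T \setminus x))$ is connected. By excision, this fiber is the colimit of the spaces $\fib(\cY(U') \to \cY(U))$, where $U'$ runs through the open subschemes containing $U$ and $x$. So $\sigma$ is trivial on some $U'$, contradicting maximality.

(2) Put $m = n - \dim X$. The space $\cY(X \times \Delta^q)$ is $(m-q)$-connected for every $q$. Hence the geometric realization $(\Sing \cY)(X)$ is $m$-connected; see e.g.\ \cite[Lemma 2.4]{ERW}. Sheafification does not change the values on henselian local schemes. So $\LNis \Sing \cY$ is $n$-preconnected by (1). Iterate, and pass to the colimit.
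\end{proof}

\begin{lemma} \label{lemm:generic-conn}
Let $\cE$ be a pointed motivic space over $S$. Suppose that $\cE(\Spec \cO_{X,\xi})$ is $n$-connected whenever $X \in \Sm_S$ and $\xi$ is a generic point of a fiber of $X \to S$. Then $\cE$ is $n$-connected.

In particular, an $n$-preconnected motivic space is $(n-e)$-connected.
\end{lemma}
\begin{proof}
The last claim follows from the first, since $\dim \cO_{X,\xi} \le e$. For the first, we pass to iterated loop sheaves and assume that $n=0$.

Let $x \in X \in \Sm_S$ lie over $s \in S$, and let $\sigma \in \cE(X)$. We must show that $\sigma$ is trivial on the henselization $X^h_x$. Shrinking $X$, we may assume that $X_s$ is irreducible, of dimension $r$ and with generic point $\xi$. By assumption, $\sigma$ is trivial outside a closed subset $Z \subset X$ with $\xi \notin Z$. We may assume that $x \in Z$.

Apply Theorem \ref{thm:gabber} to $Z_s \subset X_s$, and lift the resulting $r$ functions to a neighborhood of $x$ in $X$. We obtain a map $\varphi\colon X \to \A^1 \times \A^{r-1}_S$ which is \'etale at $x$, induces an isomorphism of residue fields at $x$, and is such that $Z \to \A^{r-1}_S$ is quasi-finite at $x$.

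Let $T$ be the henselization of $\A^{r-1}_S$ at the image of $x$. In the notation of \S\ref{sec:line}, the map $\varphi$ identifies $X^h_x$ with $H_w$, for some $w \ne \infty$. By quasi-finiteness, $\eta_w$ does not map to $Z$. So $\sigma$ is trivial on $O_w$, by Lemma \ref{lemm:local}(2). Proposition \ref{prop:adelic} now provides a section $\tilde\sigma \in \cE(\PP^1_T)$ which restricts to $\sigma$ on $H_w$ and is trivial on $H_\infty$. In particular $\tilde\sigma$ is trivial on the section at infinity. Since $\cE$ is motivic, $\tilde\sigma$ is constant on both affine charts, and hence trivial on $\A^1_T$. So $\sigma$ is trivial on $H_w$.
\end{proof}

Combining the two lemmas, we see that $\Lmot$ takes pointed $n$-connected sheaves to $(n-e)$-connected ones. The following result is a stronger form of Theorem \ref{thm:base}(1).

\begin{theorem} \label{thm:preconn}
Let $\cF \to \cX \to \cY$ be a fiber sequence of pointed connected sheaves on $\Sm_S$. If $\cF$ and $\cX$ are motivic and $e$-preconnected, then $\cY$ is motivic.
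\end{theorem}
\begin{proof}
The long exact sequence of homotopy sheaves and Lemma \ref{lemm:preconn}(1) show that $\cY$ is $e$-preconnected too.

We argue by induction on $\dim S$, starting with the empty scheme. Whether $\cY \to \cY^{\A^1}$ is an equivalence can be tested on henselian local schemes, so we may assume that $S$ is local. Let $i\colon s \to S$ be the closed point and $j\colon U \to S$ its complement. By induction $j^* \cY$ is motivic.

Let $\cE$ be one of $\cF$, $\cX$, $\cY$. Then $j_* j^* \cE$ is motivic. If $\xi$ is a generic point of a fiber of $X \in \Sm_S$, then $\Spec \cO_{X,\xi} \times_S U$ is empty or has dimension $\le e-1$. So the sections of $\cE$ over this scheme form a simply connected space. By Lemma \ref{lemm:generic-conn}, the sheaf $j_* j^* \cE$ is simply connected. It follows that
\[ \cE' = \fib(\cE \to j_* j^* \cE) \]
is connected. We thus have a fiber sequence $\cF' \to \cX' \to \cY'$ of pointed connected sheaves, all of which restrict to $*$ on $U$. The sheaves $\cF'$, $\cX'$ and $\Omega \cY'$ are motivic.

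By the localization theorem \cite[\S3, Theorem 2.21]{MV}, the functor $i_*$ identifies $\Spc(s)$ with the full subcategory of $\Spc(S)$ consisting of the objects which restrict to $*$ on $U$. Hence $\Omega \cE' \simeq i_* G_{\cE}$ for a group $G_{\cE}$ in $\Spc(s)$, naturally in $\cE$.

Now consider $i_*$ as a functor between categories of Nisnevich sheaves. It preserves limits and commutes with $(-)^{\A^1}$. If $T$ is essentially smooth and henselian local over $S$, then $T \times_S s$ is henselian local or empty, and every henselization of a smooth $s$-scheme arises in this way. So $i_*$ commutes with $\B$ and is conservative. In particular it preserves and detects motivic sheaves.

Since $\cE'$ is connected, we find that
\[ \cE' \simeq \B \Omega \cE' \simeq i_* \B G_{\cE}. \]
Therefore $\B G_{\cF} \to \B G_{\cX} \to \B G_{\cY}$ is a fiber sequence of pointed connected sheaves over the residue field of $s$, and its first two terms are motivic. By Theorem \ref{thm:field}, so is the third. Thus $\cY'$ is motivic. Finally, Lemma \ref{lemm:formal}(1), applied to $\cY' \to \cY \to j_* j^* \cY$, shows that $\cY$ is motivic.
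\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:base}]
(1) This follows from Theorem \ref{thm:preconn} and Lemma \ref{lemm:preconn}(1).

(2) Put $G = \Omega \cY$, so that our fiber sequence is $\cF \to \cF_{hG} \to \B G$. Since $\Lmot$ preserves finite products, $\Lmot G$ is a group acting on $\Lmot \cF$. We get a map from our fiber sequence to the fiber sequence
\[ \Lmot \cF \to (\Lmot \cF)_{h \Lmot G} \to \B \Lmot G. \]
On each term this map is a colimit of motivic equivalences, hence a motivic equivalence. It remains to see that the last two terms are motivic.

The group $G$ is $e$-connected. So $\Lmot G$ is $e$-preconnected by Lemma \ref{lemm:preconn}, and hence connected by Lemma \ref{lemm:generic-conn}. Theorem \ref{thm:preconn}, applied to $\Lmot G \to * \to \B \Lmot G$, shows that $\B \Lmot G$ is motivic. The middle term is then motivic by Lemma \ref{lemm:formal}(1).
\end{proof}

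We conclude with some consequences. Write $\SHS(S)$ for the category of $\A^1$-invariant sheaves of spectra. Below, $\Omega^\infty$ and $\Sigma^\infty$ refer to the simplicial circle and are formed in Nisnevich sheaves.

\begin{corollary} \label{cor:base}
Let $S$ be a noetherian scheme of dimension $\le e$.
\begin{enumerate}
\item If $M$ is an abelian sheaf on $\Sm_S$ such that $H^n(-,M)$ is $\A^1$-invariant for $n \le e+1$, then $M$ is strictly $\A^1$-invariant.
\item The functor $\Omega^\infty$ is an equivalence from the $e$-connected objects of $\SHS(S)$ to the $e$-connected commutative monoids in $\Spc(S)$.
\item If $E$ is an $e$-connected sheaf of spectra, then $\Lmot \Omega^\infty E \simeq \Omega^\infty \Lmot E$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The sheaf $K(M,e+1)$ is motivic and $e$-connected. Apply Theorem \ref{thm:base}(1) repeatedly.

(2) In Nisnevich sheaves, $\Omega^\infty$ is an equivalence between $e$-connected spectra and $e$-connected commutative monoids. If $E$ is $e$-connected and $\Omega^\infty E$ is motivic, then every $\Omega^\infty \Sigma^n E$ is motivic by Theorem \ref{thm:base}(1). That is, $E$ is $\A^1$-invariant.

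(3) By Theorem \ref{thm:base}(2), the motivic spaces $\Lmot \Omega^\infty \Sigma^n E$, for $n \ge 0$, form an $\Omega$-spectrum. This spectrum is $\A^1$-invariant and receives a levelwise motivic equivalence from $E$, so it is $\Lmot E$.
\end{proof}

\begin{corollary} \label{cor:freudenthal}
Let $S$ be a noetherian scheme of dimension $\le e$, and let $\cX$ be a pointed $n$-connected motivic space over $S$, with $n \ge e+1$. Then the maps
\[ \cX \to \Omega \Lmot \Sigma \cX \qquad \text{and} \qquad \cX \to \Omega^\infty \Lmot \Sigma^\infty \cX \]
have $(2n-e)$-connected fibers. If the image of $\cX$ in $\SHS(S)$ is zero, then $\cX \simeq *$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:base}(2) and Corollary \ref{cor:base}(3), the two maps are the motivic localizations of $\cX \to \Omega \Sigma \cX$ and $\cX \to \Omega^\infty \Sigma^\infty \cX$. These have $n$-connected targets, and $2n$-connected fibers by the classical Freudenthal theorem. By Theorem \ref{thm:base}(2), the functor $\Lmot$ preserves the two fiber sequences. By Lemmas \ref{lemm:preconn} and \ref{lemm:generic-conn}, it lowers the connectivity of the fibers by at most $e$.

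If $\Lmot \Sigma^\infty \cX \simeq 0$, we conclude that $\cX$ is $(2n-e)$-connected. Since $2n-e > n$, repeating the argument shows that $\cX$ is $m$-connected for all $m$.
\end{proof}

\begin{remark}
Corollaries \ref{cor:morel} and \ref{cor:base}(2) extend the $S^1$-half of the motivic recognition principle \cite[\S3.1]{EHKSY} to all fields and, for $e$-connected objects, to all noetherian bases of dimension $\le e$. We say nothing here about the other half, which concerns framed transfers and $\Gm$-stabilization.
\end{remark}

\begin{example} \label{ex:dvr}
Let $S$ be the spectrum of a discrete valuation ring, with closed point $i\colon s \to S$. Let $\cN$ be the N\'eron model of an elliptic curve $E$ with split multiplicative reduction of type $\mathrm{I}_1$, so that $\cN_s \simeq \Gm$.

If $X \in \Sm_S$ is connected with function field $K$, then $\cN(X) = E(K)$. Thus the free abelian sheaf $\Z[\cN]$ is given by $X \mapsto \Z[E(K)]$. It is $\A^1$-invariant because $E(K(t)) = E(K)$. It has no higher cohomology, because on each $X$ it is pushed forward from the generic point.

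Since $\cN$ is smooth, restriction to the closed fiber is an epimorphism $\Z[\cN] \to i_* \Z[\Gm]$. Let $M$ be its kernel. Then $H^0(X,M)$ and $H^1(X,M)$ are the kernel and cokernel of $\Z[\cN](X) \to \Z[\Gm](X_s)$, so they are $\A^1$-invariant. However,
\[ H^2(X,M) \simeq H^1(X_s, \Z[\Gm]) \]
is not $\A^1$-invariant, by Example \ref{ex:ZGm}. So $M$ is strongly but not strictly $\A^1$-invariant.

Together with Example \ref{ex:ZGm}, this shows that the bounds in Theorem \ref{thm:base}(1) and Corollary \ref{cor:base}(1) are optimal for $e \le 1$. We do not know whether they are optimal for $e \ge 2$.
\end{example}

\end{document}
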